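\documentclass[runningheads,envcountsame,a4paper]{llncs}
\usepackage{amsmath,amssymb}

\newcommand{\AP}{\mathit{AP}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\X}{\mathsf{X}\,}
\newcommand{\U}{\mathbin{\mathsf{U}}}
\newcommand{\F}{\mathsf{F}\,}
\newcommand{\G}{\mathsf{G}\,}
\newcommand{\cut}{\mathit{cut}}
\newcommand{\val}{\mathit{val}}
\newcommand{\sel}{\mathit{sel}}
\newcommand{\rest}{\mathit{rest}}
\newcommand{\far}{\mathit{far}}
\newcommand{\Prod}{\mathit{Prod}}
\newcommand{\Lim}{\mathit{Lim}}
\newcommand{\fetch}{\mathbin{@}}

\begin{document}

\title{The Complexity of Translating Automata into Linear-time Temporal Logic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\titlerunning{The Complexity of Translating Automata into LTL}
\institute{}
\maketitle

\begin{abstract}
We show that automata can be translated into Linear-time Temporal Logic (LTL) in polynomial time. If the language of a nondeterministic B\"uchi automaton is definable in LTL at all, then our algorithm outputs a defining formula with polynomially many distinct subformulas. Written out without sharing, this formula has singly-exponential length and polynomial nesting depth. The best previous translation for infinite words starts from a deterministic counter-free automaton and yields triply-exponential length and doubly-exponential depth. As consequences, we obtain first-order sentences of polynomial length, cascades of polynomially many flip-flops for counter-free automata, and a tight exponential bound for eliminating auxiliary propositions from LTL formulas.
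\end{abstract}

\section{Introduction}

Linear-time Temporal Logic (LTL)~\cite{Pnueli} and finite automata are the two standard ways to describe the computations of a reactive system. Verification algorithms usually translate formulas into automata, and the cost of doing so is known to be exponential~\cite{VW}. This paper is about the opposite direction.

One place where that direction is needed is \emph{model counting}~\cite{FT}, whose complexity was analyzed by Torfah and Zimmermann~\cite{TZ}. To measure how badly a system violates a specification, one describes the system by a formula, adds the negated specification, and counts the models $u.v^\omega$ with $|u.v|=k$. A system is easy to describe with auxiliary propositions for its states. However, these propositions change what is counted. One observable behavior may be produced by many paths, and a path may have a longer period than the behavior it produces. To count behaviors, one needs a formula over the observable propositions only, i.e., one has to translate an automaton into LTL.

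It is classical when this is possible. LTL has the expressive power of first-order logic~\cite{Kamp,GPSS}, and a regular language is first-order definable if and only if its syntactic semigroup is aperiodic~\cite{Sch,MP,Thomas,Perrin}; see~\cite{DG} for a survey. The cost of the translation has remained open. On finite words, Wilke~\cite{Wilke} translated counter-free deterministic automata into formulas of doubly-exponential length. Maler and Pnueli~\cite{MalerPnueli} used the Krohn--Rhodes decomposition~\cite{KR} to obtain formulas with past operators. On infinite words, the first elementary bound for LTL is due to Boker, Lehtinen, and Sickert~\cite{BLS}, who translated counter-free deterministic automata into formulas of triply-exponential length and doubly-exponential nesting depth. They also proved lower bounds, which are linear for deterministic automata and quadratic for nondeterministic ones. We are not aware of any later improvement.

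We show that the cost is \emph{polynomial}, where the size of a formula is the number of its distinct subformulas. This is the measure that governs the usual algorithms for satisfiability, model checking, and model counting. Our translation runs in polynomial time and applies to every nondeterministic B\"uchi automaton whose language is definable in LTL. The automaton itself does not have to be counter-free. If shared subformulas are written out, the length is singly exponential, which still saves two exponentials over~\cite{BLS}. For first-order logic no sharing is needed: we obtain sentences of polynomial length.

The formula cuts a word into longer and longer blocks and maintains the syntactic class of each block. It alternates between two operations. The first one merges neighboring blocks by a local rule. The second one merges arbitrarily long stretches of blocks whose product is determined by the two ends of the stretch. Polynomially many operations suffice. The main difficulty is that the second operation requires polynomial-\emph{space} computations in the syntactic semigroup, which a small Boolean circuit cannot be expected to perform. We let the word do this work. After polynomially many local merges, each block that matters contains a complete binary tree of polynomial height, and on such a tree nested until-operators evaluate a quantified Boolean formula.

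The individual tools have earlier sources. The local rule combines run compression with the deterministic coin tossing of Cole and Vishkin~\cite{CV}, as in the locally consistent parsing of Mehlhorn, Sundar, and Uhrig~\cite{MSU}. The second operation uses an argument on Green's relations that is familiar from the theorems of Sch\"utzenberger and Simon~\cite{Sch,Simon,Colcombet}. The number of rounds is bounded using a theorem of Jecker~\cite{Jecker}. Finally, Markey and Schnoebelen~\cite{MS} evaluated quantified Boolean formulas by LTL on exponentially long words to prove hardness of model checking compressed paths. We use this idea for an upper bound.

\section{Preliminaries}

Let $\AP$ be a finite set of atomic propositions and $\Sigma=2^{\AP}$. LTL formulas are built from propositions by Boolean connectives, Next~$\X$, and Until~$\U$. Eventually~$\F$ and Globally~$\G$ are derived as usual. Whether a formula holds at position~$i$ of $w\in\Sigma^\omega$ depends only on the suffix $w_{\ge i}$. The language $L(\varphi)$ consists of the words satisfying $\varphi$ at position~$0$, and languages of this form are \emph{LTL-definable}.

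The \emph{size} $|\varphi|$ is the number of distinct subformulas of $\varphi$. Accordingly, algorithms represent formulas as directed acyclic graphs. The \emph{length} of $\varphi$ is the number of nodes of its syntax tree. A formula of size $s$ has length at most $2^s$ and nesting depth at most $s$.

A \emph{B\"uchi automaton} $\A$ has a set $Q$ of $n$ states, sets of initial and accepting states, and for all $p,q\in Q$ a propositional formula over $\AP$ describing the letters that lead from $p$ to $q$. It may be nondeterministic. Its language $L(\A)$ consists of the words with a run that starts in an initial state and visits accepting states infinitely often. We write $|\A|$ for the length of its description, including $\AP$.

We use two standard facts. A polynomial-time function has Boolean circuits that can be constructed in polynomial time. For polynomial space we have the following form of the \textsc{Pspace}-hardness of quantified Boolean formulas.

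\begin{proposition}[\cite{Savitch,SM}]\label{prop:qbf}
Let $f$ be computable in polynomial space and have outputs of polynomial length. Given $N$ and $b$ in unary, one can compute in polynomial time a prenex quantified Boolean formula with $N$ free variables whose value on each $z\in\{0,1\}^N$ is the $b$-th bit of $f(z)$.
\end{proposition}

\section{Computing with Syntactic Classes}

In this section, we introduce the values that our formulas compute with. Fix a B\"uchi automaton $\A$ with $n$ states such that $L=L(\A)$ is LTL-definable.

For $u,v\in\Sigma^+$, let $u\sim v$ if for all $x,y\in\Sigma^*$ and $z\in\Sigma^+$ we have
\[
xuyz^\omega\in L\Leftrightarrow xvyz^\omega\in L
\qquad\text{and}\qquad
x(uy)^\omega\in L\Leftrightarrow x(vy)^\omega\in L .
\]

\begin{proposition}[\cite{Arnold,Perrin}, see also~\cite{DG,PP}]\label{prop:arnold}
The relation $\sim$ is a congruence of finite index on $\Sigma^+$. If $u_i\sim v_i$ for all $i$, then $u_0u_1\cdots\in L$ if and only if $v_0v_1\cdots\in L$. As $L$ is LTL-definable, every $u\in\Sigma^+$ satisfies $u^k\sim u^{k+1}$ for all large $k$.
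\end{proposition}

For $w,w'\in\Sigma^\omega$, let $w\sim w'$ if $xw\in L\Leftrightarrow xw'\in L$ for all $x\in\Sigma^*$. A finite word is never equivalent to an infinite one. We extend concatenation by $wy=w$ for infinite $w$. By Proposition~\ref{prop:arnold}, finite and infinite concatenations respect $\sim$. Hence,
\[
S=(\Sigma^+\cup\Sigma^\omega)/{\sim}
\]
is a finite aperiodic semigroup. The classes of infinite words form an ideal $T$ of $S$, and $tx=t$ for all $t\in T$ and $x\in S$. Infinite concatenation induces a product $\pi\colon S^\omega\rightarrow T$. It satisfies $\pi(x_0,x_1,\ldots)=x_0\,\pi(x_1,\ldots)$ and is invariant under grouping consecutive factors. We write $x^\omega$ for $\pi(x,x,\ldots)$, $[w]$ for the class of $w$, and $S^1$ for $S$ with a new identity~$1$.

Let $x\preceq y$ if $x\in S^1yS^1$. We write $x\equiv y$ if $x\preceq y\preceq x$, and $x\prec y$ if $x\preceq y$ but not $y\preceq x$. Thus, $\equiv$ is Green's relation $\mathcal J$. The \emph{depth} of an idempotent $e\in S$ is the largest $d$ such that there are idempotents $e_1\succ e_2\succ\cdots\succ e_d=e$ in $S$.

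\subsection{Codes}

For $u\in\Sigma^+$, let $h(u)$ be the following Boolean matrix with rows and columns indexed by $Q\times\{0,1\}$. Its entry at $((p,b),(q,b'))$ is $1$ if there is a path from $p$ to $q$ on $u$ such that $b'=1$ holds exactly if $b=1$ or the path enters an accepting state. We have $h(uv)=h(u)h(v)$. For $w\in\Sigma^\omega$, let $h(w)$ be the set of states from which $w$ is accepted.

In both cases, words with the same image under $h$ are equivalent. We call $h(y)$ a \emph{code} of $[y]$, and we give $1$ a code of its own. With two bits indicating the kind, every code is a string of $\lambda=4n^2+2$ bits. In particular, $|S|\le 2^\lambda$. An element may have several codes.

Codes of $xy$ and of $x^\omega$ can be computed in polynomial time from codes of $x$ and $y$. For the first, one multiplies two matrices, takes the predecessors of a set of states, or returns an argument. For the second with $x\notin T$, one determines the states that can reach an accepting cycle in the graph given by the matrix. The code of $x$ also shows whether $x\in T$, and in that case whether the words in $x$ belong to $L$.

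\begin{lemma}\label{lem:bounds}
Let $a=4n^2$ and $D=2n^2+n+2$. Every $x\in S$ satisfies $x^a=x^{a+1}$, and every idempotent of $S$ has depth at most $D$.
\end{lemma}

\begin{proof}
We use two results on Boolean $N\times N$ matrices, with $N=2n$.
\begin{itemize}
\item The sequence of powers of a matrix is periodic from the exponent $(N-1)^2+1$ on~\cite{Schwarz}.
\item If $f_1,\ldots,f_d$ are distinct matrices with $f_if_j=f_{\max(i,j)}$ for all $i,j$, then $d\le (N^2+N+2)/2$~\cite{Jecker}.
\end{itemize}
For $x\notin T$, the sequence $x^a,x^{a+1},\ldots$ is periodic by the first result and eventually constant by Proposition~\ref{prop:arnold}. So it is constant. Elements of $T$ are idempotent.

Any two elements of $T$ are $\equiv$-equivalent. It therefore suffices to show $d\le D-1$ for a chain $e_1\succ\cdots\succ e_d$ of idempotents outside $T$. We normalize the chain from the top. If $e_{i+1}=xe_iy$, then $e'=e_iye_{i+1}xe_i$ is idempotent, and $e'\equiv e_{i+1}$ because $xe'y=e_{i+1}$. Replacing $e_{i+1}$ by $e'$, we can assume $e_{i+1}=e_ie_{i+1}e_i$ for all $i$.

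Let $f_1$ be the idempotent power of a code of $e_1$. Let $f_{i+1}$ be the idempotent power of $f_igf_i$, where $g$ is a code of $e_{i+1}$. Then $f_i$ is a code of $e_i$, so these matrices are distinct. They satisfy $f_if_j=f_{\max(i,j)}$, and the second result yields $d\le 2n^2+n+1$.\qed
\end{proof}

\subsection{Smooth Sequences}

Suppose that $x\in S$ satisfies $x\preceq e$ for some idempotent $e\in S$. Among all ways of writing $x=peq$ with $p,q\in S^1$ and an idempotent $e\in S$ of maximal depth, we take the one with the lexicographically least triple of codes. We call it the \emph{decomposition} of $x$.

Let $x$ and $x'$ have the decompositions $peq$ and $p'e'q'$. Their \emph{link} is the element $z=eqp'e'$. Note that $xx'=pzq'$, $z\preceq e$, and $z\preceq e'$. The pair $(x,x')$ is \emph{smooth} if $e\equiv z\equiv e'$. A nonempty sequence is smooth if all its elements have decompositions and all pairs of consecutive elements are smooth.

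\begin{lemma}\label{lem:smooth}
The product of a finite smooth sequence $x_1,\ldots,x_k$ depends only on $x_1$ and $x_k$. The product of an infinite smooth sequence $x_1,x_2,\ldots$ depends only on $x_1$.
\end{lemma}

\begin{proof}
We need two basic facts on finite semigroups~\cite{PP,Colcombet}. First, $y\in eS^1$ and $y\equiv e$ imply $yS^1=eS^1$, and symmetrically on the other side. Second, in an aperiodic semigroup, $yS^1=y'S^1$ and $S^1y=S^1y'$ imply $y=y'$. Together they show:
\begin{quote}
$(*)$ For idempotents $e\equiv f$, at most one $y\in eSf$ satisfies $y\equiv e$.
\end{quote}

Let $x_j=p_je_jq_j$ be the decompositions and let $z_j$ be the link of $x_j$ and $x_{j+1}$. All $e_j$ and $z_j$ are $\equiv$-equivalent. For $i\le j$, put $y_{i,j}=e_iz_i\cdots z_{j-1}\in e_iSe_j$. We claim $y_{i,j}\equiv e_i$, which is clear for $j=i$. By the first fact, $e_j=z_js$ for some $s\in S^1$. Hence, $y_{i,j}=y_{i,j}e_j=y_{i,j+1}s$, so $y_{i,j+1}\equiv y_{i,j}$, and the claim follows by induction.

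We have $x_1\cdots x_k=p_1y_{1,k}q_k$. By $(*)$, the element $y_{1,k}$ is determined by $e_1$ and $e_k$. This proves the first statement.

In an infinite sequence, some idempotent $f$ equals $e_j$ for infinitely many $j$. If $i<j$ are two such indices, then $y_{i,j}=f$ by $(*)$. Grouping the factors gives $\pi(x_1,x_2,\ldots)=p_1yf^\omega$ for some $y\in e_1Sf$ with $y\equiv e_1$. Write $e_1=ys$ and put $y'=fse_1$. Then $yy'=e_1$. Furthermore, $y'y\in fSf$ and $y(y'y)y'=e_1$, so $y'y=f$ by $(*)$. Thus, the product is
\[
p_1\,y\,(y'y)^\omega=p_1\,(yy')^\omega=p_1\,e_1^\omega ,
\]
which depends only on $x_1$.\qed
\end{proof}

We denote the two products by $\Prod(x_1,x_k)$ and $\Lim(x_1)$.

\begin{lemma}\label{lem:pspace}
Given $\A$ and codes of $x$ and $x'$, one can decide in polynomial space whether $(x,x')$ is smooth, and compute codes of $\Prod(x,x')$ and $\Lim(x)$ whenever these are defined.
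\end{lemma}

\begin{proof}
To test whether a matrix is a code, guess a word letter by letter and maintain its matrix. By Savitch's theorem, this can be done deterministically in polynomial space. By Ramsey's theorem, a set of states is a code if and only if it is $h(uv^\omega)$ for some $u,v\in\Sigma^+$, and this set is computed from $h(u)$ and $h(v)$. So we can enumerate all codes in polynomial space.

The definition of $\sim$ quantifies over contexts, and it suffices to try their codes. Hence, we can test whether two codes denote the same element. The relation $\preceq$ is then decided by trying all pairs of factors, the depth of an idempotent by trying all sequences of at most $D$ codes, and decompositions are found by trying all triples of codes.

This decides smoothness. If $peq$ and $p'e'q'$ are the decompositions of $x$ and $x'$, then the proof of Lemma~\ref{lem:smooth} gives $\Lim(x)=pe^\omega$ and $\Prod(x,x')=pyq'$, where $y\in eSe'$ with $y\equiv e$ is again found by enumeration. If a search fails, we output a fixed string. The algorithm thus runs in polynomial space on all inputs.\qed
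\end{proof}

\section{Translating B\"uchi Automata}

In this section, we prove our main result.

\begin{theorem}\label{thm:main}
There is a polynomial-time algorithm that, given a B\"uchi automaton $\A$, computes an LTL formula $\varphi$ over the same propositions such that $L(\varphi)=L(\A)$ whenever $L(\A)$ is LTL-definable.
\end{theorem}

In particular, $\varphi$ has size and nesting depth $|\A|^{O(1)}$ and length $2^{|\A|^{O(1)}}$.

We first explain how formulas describe a factorization of a word into blocks, and how blocks are merged. Then we give a local rule that merges at least two blocks at a time. Iterating this rule produces the trees on which we evaluate the functions of Lemma~\ref{lem:pspace}. These in turn let us merge smooth stretches. The construction itself never uses definability, which is needed only for its correctness.

A \emph{register} is a tuple of formulas. Its \emph{content} at a position of a word is the tuple of their truth values. We use two ways of defining new registers.
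\begin{itemize}
\item We can apply a Boolean circuit to the contents of existing registers. This adds one subformula per gate. In particular, we can compute products and $\omega$-powers of codes.
\item For a register $\rho$ and a formula $c$, the register $\rho\fetch c$ consists of the formulas $\X(\neg c\U(c\wedge\psi))$, where $\psi$ ranges over $\rho$. It holds the content of $\rho$ at the first strictly later position satisfying $c$, if there is one.
\end{itemize}
The \emph{cost} of a construction is the number of subformulas it adds. Since subformulas are shared, the cost does not depend on the sizes of the registers it starts from. Every construction below can be carried out in time polynomial in $|\A|$ and its cost.

\subsection{Factorizations}

A \emph{factorization} consists of a formula $\cut$ and a register $\val$ such that the following holds for every $w\in\Sigma^\omega$.
\begin{itemize}
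\item Infinitely many positions, called \emph{cuts}, satisfy $\cut$.
\item At every position $i$, the register $\val$ holds a code of an element $\val(i)\in S$. If $i_1<i_2<\cdots$ are the cuts strictly after $i$, then
\begin{equation}\label{eq:inv}
[w_{\ge i}]=\pi\big(\val(i),\val(i_1),\val(i_2),\ldots\big).
\end{equation}
\end{itemize}
A \emph{block} is an interval from a cut up to, but excluding, the next cut. Its \emph{value} is the element $\val(i)$ at its first position $i$. A block is \emph{proper} if its value is not in $T$.

In the \emph{initial} factorization, every position is a cut and $\val$ holds the matrix of the current letter. Each entry of this matrix is a transition label of $\A$ or false.

When reasoning about a factorization on a fixed word, we number its cuts $0,1,2,\ldots$ and write $x_0,x_1,\ldots$ for the values of its blocks. By iterating ${}\fetch\cut$, the content of any register at the cuts $j+1,j+2,\ldots$ is available at cut~$j$.

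To merge blocks, we specify a formula $\sel$, which \emph{selects} some of the cuts and is false elsewhere. We also have to supply a register $\rest$ that holds at each cut $j$ a code of
\begin{equation}\label{eq:rest}
\rest(j)=
\begin{cases}
x_j\cdots x_{r-1} & \text{if $r$ is the first selected cut with $r\ge j$,}\\
\pi(x_j,x_{j+1},\ldots) & \text{if there is no such cut.}
\end{cases}
\end{equation}
The empty product is $1$. The result of the \emph{merge} is given by
\[
\cut'=\sel\vee(\cut\wedge\neg\F\sel),
\qquad
\val'=\val\cdot(\rest\fetch\cut).
\]

\begin{lemma}\label{lem:merge}
The result of a merge is a factorization whose cuts are among the old cuts. Every proper new block extends from a selected cut $j$ to the next selected cut $r$. Its value is $x_j\cdots x_{r-1}$, and the old blocks it consists of are proper.
\end{lemma}

\begin{proof}
If only finitely many cuts are selected, all old cuts after them remain cuts. So there are always infinitely many new cuts.

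Let $i$ be a position and let $j$ be the first old cut after it. If there is a selected cut $r\ge j$, the first one is the next new cut after $i$, and $\val'(i)=\val(i)x_j\cdots x_{r-1}$. Otherwise, $\val'(i)=[w_{\ge i}]\in T$ by~\eqref{eq:inv}.

Hence, there are two possibilities for the new sequence in~\eqref{eq:inv}. Either it arises from the old one by grouping factors, or it consists of finitely many groups, then the product of all remaining old factors, and then further factors. In the latter case, these further factors are absorbed, as they follow an element of $T$. In both cases \eqref{eq:inv} is preserved.

Finally, if a new block is proper, there is a selected cut after its first position. So its first position is selected as well, and its value is as claimed. None of the factors is in $T$, since $T$ is an ideal.\qed
\end{proof}

\subsection{Halving a Factorization}

An LTL formula cannot select every second cut, as it cannot count modulo two. It can achieve the same effect by treating repetitions separately.

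\begin{lemma}\label{lem:halving}
At cost polynomial in $n$, every factorization can be turned into one whose cuts are among the old cuts and in which every proper block consists of at least two proper old blocks and has the product of their values as its value.
\end{lemma}

\begin{proof}
We perform two merges.

The first merge selects the cuts $j$ such that the codes held by $\val$ at the cuts $j$ and $j+1$ differ. If the first selected cut $r\ge j$ exists, then $x_j=\cdots=x_r$, and Lemma~\ref{lem:bounds} gives $\rest(j)=x_j^{\min(r-j,a)}$. Otherwise, $\rest(j)=x_j^\omega$. Thus, $\rest(j)$ is computed by a circuit from the code of $x_j$, the truth value of $\F\sel$, and the truth values of $\sel$ at the cuts $j,\ldots,j+a-1$.

From now on, cuts and values $x_j$ refer to the result of the first merge. Give each cut $j$ a \emph{color} $\kappa_j$, namely the code which the \emph{original} register $\val$ holds at that position. If block $j$ is proper, then it starts at a selected cut and ends before the next selected cut. The original code changes right after the former and then stays the same up to and including the latter. Therefore,
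\begin{equation}\label{eq:color}
\kappa_j=\kappa_{j+1}\quad\text{implies}\quad x_j\in T .
\end{equation}

We reduce the number of colors by deterministic coin tossing. If $\kappa_j=\kappa_{j+1}$, the new color of $j$ is a special symbol. Otherwise, it is the pair $(\ell,b)$, where $\ell$ is the first bit position in which $\kappa_j$ and $\kappa_{j+1}$ differ and $b$ is the bit of $\kappa_j$ at this position. If $\kappa_j\ne\kappa_{j+1}$, then cut $j+1$ cannot receive the same pair $(\ell,b)$, because the bit of $\kappa_{j+1}$ at position $\ell$ is not $b$. So \eqref{eq:color} is preserved. Colors with $\beta$ bits are replaced by colors with $\lceil\log_2(2\beta+1)\rceil$ bits, which is less than $\beta$ for $\beta\ge5$. After at most $\lambda$ iterations, all colors are in $\{0,\ldots,15\}$.

The second merge selects the cuts $j$ with $\kappa_j<\kappa_{j+1}>\kappa_{j+2}$. No two consecutive cuts are selected. A sequence of colors that has no equal neighbors and no such peak is strictly decreasing and then strictly increasing, so it has at most $31$ entries. Hence, if none of the cuts $j,\ldots,j+29$ is selected, then two neighbors among $\kappa_j,\ldots,\kappa_{j+31}$ are equal. By~\eqref{eq:color}, the product $x_j\cdots x_{j+30}$ is then in $T$ and absorbs all further factors. Consequently,
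\[
\rest(j)=x_j\cdots x_{\min(r,\,j+31)-1},
\]
where $r\ge j$ is the first selected cut, or $r=\infty$ if there is none. This is computed by a circuit from the data at $31$ consecutive cuts. The claim follows by applying Lemma~\ref{lem:merge} to both merges.\qed
\end{proof}

We refer to this construction as a \emph{halving}.

\subsection{Evaluating Polynomial-Space Functions}

Next, we show that a sequence of halvings lets each proper block evaluate a quantified Boolean formula on data located at the beginning of the following block.

\begin{lemma}\label{lem:clock}
Let $\Psi(z)=Q_Ky_K\cdots Q_1y_1\,\beta(z,y_1,\ldots,y_K)$ be a quantified Boolean formula with a tuple $z$ of free variables. Consider a factorization obtained by $K$ consecutive halvings, and a register $\rho$ with one formula for each variable in $z$. At cost $O(K+|z|+|\beta|)$, one can define a formula whose truth value at the first position of every proper block is the value of $\Psi$ on the content of $\rho$ at the next cut.
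\end{lemma}

\begin{proof}
For $0\le k\le K$, let $c_k$ be the cut formula after $k$ halvings, and call the corresponding blocks $k$-blocks. Define
\[
\zeta=\rho\fetch c_K
\qquad\text{and}\qquad
b_k=c_k\fetch c_{k-1}\quad(1\le k\le K).
\]
The register $\zeta$ is constant on each $K$-block and holds the required input. The formula $b_k$ is constant on each $(k-1)$-block. Within a $k$-block, it is true on the last $(k-1)$-block and false on the others. A proper $k$-block consists of at least two $(k-1)$-blocks, all of them proper. So both truth values of $b_k$ occur in it.

Let $\gamma_0=\beta(\zeta,b_1,\ldots,b_K)$ and
\[
\gamma_k=
\begin{cases}
(\X\neg c_k)\U(c_{k-1}\wedge\gamma_{k-1}) & \text{if } Q_k=\exists,\\[2pt]
\neg\big((\X\neg c_k)\U(c_{k-1}\wedge\neg\gamma_{k-1})\big) & \text{if } Q_k=\forall.
\end{cases}
\]
At the first position of a $k$-block, $\gamma_k$ states that $\gamma_{k-1}$ holds at the first position of some, respectively of every, $(k-1)$-block in it.

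Fix a proper $K$-block. On each $k$-block inside it, $\zeta$ and $b_{k+1},\ldots,b_K$ are constant. By induction on $k$, the truth value of $\gamma_k$ at the first position of such a $k$-block is that of
\[
Q_ky_k\cdots Q_1y_1\,\beta(\zeta,y_1,\ldots,y_k,b_{k+1},\ldots,b_K).
\]
Hence, $\gamma_K$ is the desired formula.\qed
\end{proof}

Apply Proposition~\ref{prop:qbf} to the three functions of Lemma~\ref{lem:pspace}, and substitute the description of $\A$ for the corresponding free variables. This gives $O(\lambda)$ quantified Boolean formulas of polynomial size, one per output bit. We fix a number $K\ge\lambda+3$, polynomial in $|\A|$, that bounds the number of their quantifiers, and we pad them with dummy quantifiers.

By Lemma~\ref{lem:clock}, after $K$ halvings the following is possible at polynomial cost: at each cut $j$ with $x_j\notin T$, we can test smoothness and evaluate $\Prod$ and $\Lim$ on codes that are available at cut $j+1$.

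\subsection{Merging Smooth Stretches}

We measure progress by the following ideals of $S$. Let $B_0=S$, and for $d\ge1$ let
\[
B_d=T\cup\{\,x\in S\mid x\prec e\text{ for some idempotent $e$ of depth at least $d$}\,\}.
\]
If $x\in B_d\setminus T$, then $x^a$ is an idempotent of depth at least $d+1$. In particular, $B_D=T$ by Lemma~\ref{lem:bounds}. A factorization is \emph{$d$-deep} if, on every word, the product of the values of any three consecutive blocks lies in $B_d$.

\begin{lemma}\label{lem:round}
Let $1\le d\le D$. At cost polynomial in $|\A|$, every $(d-1)$-deep factorization can be turned into a $d$-deep one.
\end{lemma}

\begin{proof}
We apply $K$ halvings and let $x_0,x_1,\ldots$ be the resulting values. We first show that every $x_j\notin T$ has a decomposition whose idempotent has depth at least~$d$.

Such an $x_j$ is the product of the values of at least $2^K\ge 3(|S|+1)$ consecutive blocks of the given factorization. Thus, it is a product of $|S|+1$ elements of $B_{d-1}$. Two of the $|S|+1$ nonempty prefixes of this product are equal in $S$. Hence, $x_j=puq$ with $pu=p$, $u\in B_{d-1}$, and $q\in S^1$. It follows that $x_j=pu^aq$. As $x_j\notin T$, we have $u\notin T$, so $u^a$ is an idempotent of depth at least $d$. The idempotent in the decomposition of $x_j$ is at least as deep. Values in $T$ are idempotent and therefore have decompositions, too.

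Now we perform one more merge. We select cut $j$ if
\[
x_j\in T\qquad\text{or}\qquad (x_{j+1},x_{j+2})\text{ is not smooth.}
\]
The first condition is read off the code of $x_j$. If it fails, block $j$ is proper and evaluates the second condition, whose arguments are available at cut $j+1$.

To define $\rest$, we use a register $\far$. At cut $j$, it holds the code of $x_i$ for the least $i\ge j$ such that cut $i+1$ is selected, if there is one. With $\mathit{pre}=\cut\wedge(\sel\fetch\cut)$, it equals $\val$ where $\mathit{pre}$ holds and $\val\fetch\mathit{pre}$ elsewhere. We put
\[
\rest(j)=
\begin{cases}
1 & \text{if $j$ is selected,}\\
x_j & \text{otherwise, if $j+1$ is selected,}\\
x_j\cdot\Prod(x_{j+1},\far(j+1)) & \text{otherwise, if a later cut is selected,}\\
x_j\cdot\Lim(x_{j+1}) & \text{otherwise.}
\end{cases}
\]
In the last two cases $j$ is not selected, so block $j$ is proper and evaluates $\Prod$ and $\Lim$ correctly. The multiplication by $x_j$ is done by a circuit.

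In the third case, let $r\ge j+2$ be the first selected cut after $j$. Then $\far(j+1)=x_{r-1}$, and $x_{j+1},\ldots,x_{r-1}$ is smooth because none of the cuts $j,\ldots,r-1$ is selected. In the fourth case, $x_{j+1},x_{j+2},\ldots$ is smooth. By Lemma~\ref{lem:smooth}, the register $\rest$ satisfies~\eqref{eq:rest}.

It remains to show that the result is $d$-deep. Consider three consecutive new blocks. If one of them is not proper, the product of their values is in $T$. Otherwise, by Lemma~\ref{lem:merge}, they start at a selected cut $j$, and the product of their values has the form $x_jx_{j+1}x_{j+2}\cdots x_i$ with $i\ge j+2$ and no factor in $T$. So the pair $(x_{j+1},x_{j+2})$ is not smooth. Its link $z$ thus satisfies $z\prec e$, where $e$ is the idempotent in the decomposition of $x_{j+1}$ or of $x_{j+2}$. This idempotent has depth at least $d$, so $z\in B_d$. As $x_{j+1}x_{j+2}\preceq z$, the whole product is in $B_d$.\qed
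\end{proof}

\begin{proof}[of Theorem~\ref{thm:main}]
The initial factorization is $0$-deep. Applying Lemma~\ref{lem:round} for $d=1,\ldots,D$ yields, in polynomial time, a factorization in which the values of any three consecutive blocks multiply to an element of $B_D=T$.

Let $i_1<i_2<i_3$ be the first three cuts after position $0$ of a word $w$. By~\eqref{eq:inv},
\[
[w]=\val(0)\,\val(i_1)\,\val(i_2)\,\val(i_3).
\]
We compute a code of this product at position $0$. It is the set $h(w')$ for some word $w'\sim w$. Let $\varphi$ state that this set contains an initial state of $\A$. Then $w$ satisfies $\varphi$ if and only if $w'\in L$, which holds if and only if $w\in L$.\qed
\end{proof}

\section{Further Translations}

In this section, we apply Theorem~\ref{thm:main} to other sources and targets.

\subsection{The Case of Finite Words}

On nonempty finite words, we use the usual semantics in which $\X\psi$ is false at the last position.

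\begin{theorem}\label{thm:finite}
Given a nondeterministic finite automaton whose language $R\subseteq\Sigma^+$ is LTL-definable, one can compute an LTL formula for $R$ in polynomial time.
\end{theorem}

\begin{proof}
Let $\$$ be a new proposition. The language $R\,\{\$\}^\omega$ is LTL-definable and has a B\"uchi automaton with one additional state. Let $\varphi$ be the formula given by Theorem~\ref{thm:main}. We evaluate its subformulas on $\{\$\}^\omega$ and translate them bottom-up, writing $\psi'$ for the translation of $\psi$.
\begin{itemize}
\item The proposition $\$$ becomes false. Other propositions and Boolean connectives are kept.
\item $\X\psi$ becomes $\neg\X\neg\psi'$ if it holds on $\{\$\}^\omega$, and $\X\psi'$ otherwise.
\item $\psi\U\chi$ becomes $(\psi'\U\chi')\vee\G\psi'$ if it holds on $\{\$\}^\omega$, and $\psi'\U\chi'$ otherwise.
\end{itemize}
By induction, $u\in\Sigma^+$ satisfies $\psi'$ if and only if $u\{\$\}^\omega$ satisfies $\psi$.\qed
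\end{proof}

This has a consequence for the Krohn--Rhodes decomposition. A \emph{cascade of flip-flops} is a sequence of bits, each of which is set, reset, or kept in every step, depending on the input letter and on the old values of the bits before it.

\begin{corollary}
The current state of a counter-free deterministic automaton can be computed by a cascade of polynomially many flip-flops, with update and output circuits of polynomial size.
\end{corollary}

\begin{proof}
For each state $q$, the reversal of the set of nonempty words leading to $q$ is LTL-definable~\cite{MP,Kamp} and is recognized by the reversed automaton. Mirroring the formula of Theorem~\ref{thm:finite} gives a formula of polynomial size, with the operators Yesterday and Since, that holds exactly if the current state is $q$.

We use one bit per subformula, initially false, and one more bit to recognize the empty prefix. The new value of a subformula is determined by the letter and the old values of its proper subformulas, except that a Since-formula may also keep its own old value. So these bits form a cascade.\qed
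\end{proof}

\subsection{The Case of Auxiliary Propositions}

We return to the use of auxiliary propositions discussed in the introduction. Suppose that the observable behaviors of a system are given by a B\"uchi automaton and form an LTL-definable language. For a specification $\psi$, Theorem~\ref{thm:main} then yields in polynomial time a formula $\varphi\wedge\neg\psi$ whose models are exactly the observable violations. Thus, counting these violations reduces to the word-model counting problem of~\cite{TZ}, with the same bound and the same count.

If the system is itself given by a formula over $\AP\cup H$, where $H$ is a set of auxiliary propositions, then the cost is exponential.

\begin{theorem}
Let $\varphi$ be an LTL formula over $\AP\cup H$ such that the projection of $L(\varphi)$ to $\AP$ is LTL-definable. Then the projection is defined by a formula of size $2^{O(|\varphi|)}$. In the worst case, size $2^{\Omega(|\varphi|)}$ is necessary.
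\end{theorem}

\begin{proof}
We can ignore propositions that do not occur in $\varphi$. There is a B\"uchi automaton of size $2^{O(|\varphi|)}$ for $L(\varphi)$~\cite{VW}. We erase the propositions in $H$ from its letters and apply Theorem~\ref{thm:main}.

For the lower bound, let $\varphi_m$ state that $m$ auxiliary propositions count from $0$ to $2^m-1$ in binary and then keep their value, and that $p$ holds exactly if all of them hold. This takes size $O(m)$. The projection consists of the single word $\emptyset^{2^m-1}\{p\}^\omega$, so it is LTL-definable. By structural induction, as in~\cite{Wolper}, a formula with at most $k$ nested next-operators has the same truth value on all words $\emptyset^i\{p\}^\omega$ with $i>k$. Hence, every formula for the projection has at least $2^m-1$ nested next-operators.\qed
\end{proof}

\subsection{The Case of First-order Logic}

Finally, we consider first-order logic over the positions of a word, with the order and one unary predicate per proposition. Here, sharing can be simulated by quantifiers.

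\begin{theorem}
Given a B\"uchi automaton whose language is first-order definable, one can compute a defining first-order sentence of polynomial length in polynomial time.
\end{theorem}

\begin{proof}
The language is LTL-definable~\cite{Kamp,GPSS}. We take the formula $\varphi$ of Theorem~\ref{thm:main} and push negations to the propositions, using the Release operator. Let $s$ be the resulting size. We describe the usual evaluation game of $\varphi$ between Verifier and Falsifier.

A configuration $(\psi,i)$ consists of a subformula and a position. Verifier resolves disjunctions, Falsifier resolves conjunctions, and $\X$ advances the position. From $(\psi\U\chi,i)$, Verifier moves to an intermediate configuration $(\psi\U\chi,i,j)$ with $j\ge i$. From there, Falsifier moves to $(\chi,j)$ or to some $(\psi,l)$ with $i\le l<j$. For Release, the roles are exchanged. A configuration with a literal or a constant moves to itself. Every play reaches such a configuration within $2s$ moves.

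A configuration is represented by a tuple $C$ of variables, where a bit is encoded by whether a variable denotes the first position. A case distinction over the subformulas gives first-order formulas of polynomial length for the move relation $M(C,C')$, for the set $V(C)$ of Verifier's configurations, and for the set $W_0(C)$ of configurations with a true literal or constant. Define $W_{r+1}(C)$ as
\[
\exists C'\,\Big(M(C,C')\wedge\forall C''\,\Big(\big(M(C,C'')\wedge(V(C)\rightarrow C''=C')\big)\rightarrow W_r(C'')\Big)\Big).
\]
Since $W_r$ occurs only once, $W_{2s}$ has polynomial length. It holds for the configuration $(\varphi,0)$ if and only if Verifier wins, i.e., if and only if the word satisfies~$\varphi$.\qed
\end{proof}

\section{Discussion}

We showed that an LTL-definable language given by a B\"uchi automaton has a formula of polynomial size, which can be computed in polynomial time. The same holds on finite words, and for first-order logic the sentences have polynomial length. Eliminating auxiliary propositions from an LTL formula costs exactly one exponential.

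The algorithm does not test whether its input is definable. On other inputs it still returns a formula, which is then not equivalent to the automaton. It is also not meant to be implemented as it stands, since the quantified Boolean formulas make the degree of the polynomial large. The optimal degree lies between ours and the quadratic lower bound of~\cite{BLS}.

For LTL, our polynomial bound relies on sharing subformulas. For the length of the syntax tree we obtain a singly-exponential upper bound, but we have no matching lower bound. Whether LTL formulas of polynomial length always exist remains open.

\end{document}
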